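\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}

\title{The Roughening Transition for the Discrete Gaussian Chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We will determine the phase diagram of the discrete Gaussian chain with inverse square interaction, whose increments form a log-gas of integer charges on the circle at inverse temperature $\beta$. The critical point is $\beta=2$, whatever the short range part of the interaction. For $\beta<2$ the charge of an arc of length $L$ has variance $\frac{2}{\pi^2\beta}\ln L+O(1)$ and obeys the Berry-Esseen bound known for the circular $\beta$-ensemble. For $\beta>2$ its variance is bounded. For $\beta=2$ the variance is logarithmic, with a strictly reduced coefficient. The same holds for the real valued chain in a cosine potential of any strength, which proves the lattice form of the Schmid--Bulgadaev prediction. We will write the gas as a mixture of determinantal processes, and combine two differential equations for their Verblunsky coefficients with Gaussian integration by parts.
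\end{abstract}

\maketitle

\section{Introduction}

The discrete Gaussian chain with inverse square interaction is a random function $\phi:\Z_N\to\Z$ on the cycle $\Z_N=\Z/N\Z$, defined up to an additive constant, with weight
\begin{equation}\label{DG}
\exp\Big(-\sum_{x\in\Z_N}\sum_{r\geq1}J(r)(\phi_{x+r}-\phi_x)^2\Big),\qquad J(r)\sim\frac{\beta}{2r^2}\quad(r\to\infty).
\end{equation}
The increments $\phi_{x+1}-\phi_x$ are integer charges on the $N$-th roots of unity which interact through the potential $-\beta\ln|z-z'|$, up to short range terms. Thus \eqref{DG} is a lattice relative of the circular $\beta$-ensemble (C$\beta$E), with charges of both signs. Its counting function is $\phi_L-\phi_0$, the total charge of an arc.

The counting function of C$\beta$E has the same qualitative behaviour at all temperatures. Killip \cite{Ki} proved the central limit theorem, and Najnudel--Vir\'ag \cite{NV} gave a uniform upper bound on the variance. Feng--Tian--Wei \cite{FTW} showed that an arc with $L$ points on average has variance $\frac{2}{\pi^2\beta}\ln(2+L)+O(1)$, and proved the Berry-Esseen theorem for every $\beta>0$. There is a transition at $\beta=2$ in the tail of the bulk pair correlation \cite{As}, but it does not affect these laws. A lattice can suppress the fluctuations altogether, and the question is for which $\beta$ the logarithmic law survives.

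For \eqref{DG} this question goes back to Kjaer--Hilhorst \cite{KH}. They found a duality $\beta\leftrightarrow4/\beta$ for the couplings $J(r)=\beta/(2r^2-1/2)$, and computed the variance at the self-dual point. Slurink--Hilhorst \cite{SH} predicted that, in the rough phase, the restriction to integers does not change the coefficient of the logarithm. Fr\"ohlich--Zegarli\'nski \cite{FZ} proved localization for large $\beta$ and roughness for small $\beta$. Garban \cite{Ga} proved the invisibility of the integers for small $\beta$ and suitable couplings; see also \cite{CDL} for other long range chains.

If the integer constraint is softened to a cosine potential, one obtains the time-discretized path integral of a quantum particle in a periodic potential with Ohmic friction. Schmid \cite{Sc} and Bulgadaev \cite{Bu} predicted that the particle localizes at a value of the friction which does not depend on the strength of the potential; see also \cite{GHM,FiZw}. Their argument is perturbative at weak and at strong potential, and its conclusion has been disputed \cite{Mu,Ma}. To our knowledge, the critical point has not been located rigorously in either model.

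In this paper we will locate it for both models and describe the three regimes. Let $N\geq4$ and
\[
z_x=e^{2\pi ix/N},\qquad\lambda_k=|z_k-1|,\qquad\hat f(k)=\frac1{\sqrt N}\sum_{x\in\Z_N}f_x\bar z_x^{\,k},\qquad\langle f,g\rangle=\sum_{x\in\Z_N}f_xg_x.
\]
A \emph{symbol} is a positive function $A(k)=A(N-k)$, $1\leq k\leq N-1$. We identify it with the operator that multiplies $\hat f(k)$ by $A(k)$ and annihilates constants, and $A^{-1}$ is the operator with symbol $1/A$. We assume that, for some $\beta>0$ and $K\geq1$,
\begin{equation}\label{A}
|A(k)-\pi\beta\lambda_k|\leq K\lambda_k^2,\qquad A(k)\geq\lambda_k/K.
\end{equation}
For $0<t<\infty$, let $\phi$ be the random element of $\R^{\Z_N}/\Z\mathbf 1$ with density proportional to
\begin{equation}\label{SG}
\exp\Big(-\frac12\langle\phi,A\phi\rangle+t\sum_{x\in\Z_N}\cos2\pi\phi_x\Big).
\end{equation}
For $t=\infty$, let $\phi\in\Z^{\Z_N}/\Z\mathbf 1$ have weight $e^{-\langle\phi,A\phi\rangle/2}$. The chain \eqref{DG} is the case $t=\infty$ and $A(k)=2\sum_rJ(r)|z_{kr}-1|^2$. When $J(r)=\beta/(2r^2)$ this symbol is $\pi\beta p(1-p/2\pi)$ with $p=2\pi k/N$. It follows that \eqref{A} holds, with $K$ independent of $N$, whenever $J\geq0$ and $\sum_rr^2|J(r)-\beta/(2r^2)|<\infty$.

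The \emph{mobility} at frequency $k$ is
\[
\mu(k)=A(k)\,\E|\hat\phi(k)|^2,\qquad1\leq k\leq N-1.
\]
It would equal $1$ in the absence of the potential. Our main result is the following.

\begin{thm}\label{main}
Assume \eqref{A} and let $0<t\leq\infty$. Then $0\leq\mu(k)\leq1$, and there are $c,C,\gamma>0$, depending only on $\beta,K,t$, such that for all $N$ and $k$,
\begin{align*}
\mu(k)&\geq1-C\lambda_k^\gamma&&\text{if }\beta<2,\\
c-C\lambda_k\leq\mu(k)&\leq1-c+C\lambda_k&&\text{if }\beta=2,\\
\mu(k)&\leq C\lambda_k^\gamma&&\text{if }\beta>2.
\end{align*}
\end{thm}

There is no smallness or largeness assumption on $t$ or on the short range couplings. In particular, the phase boundary in the $(\beta,t)$ plane is the line $\beta=2$. For the counting function, the theorem gives the following uniform variance bounds.

\begin{cor}\label{variance}
Under the same assumptions, for $1\leq L\leq N/2$,
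\begin{align*}
\Big|\E(\phi_L-\phi_0)^2-\frac{2\ln L}{\pi^2\beta}\Big|&\leq C&&\text{if }\beta<2,\\
c\ln L-C\leq\E(\phi_L-\phi_0)^2&\leq\Big(\frac1{\pi^2}-c\Big)\ln L+C&&\text{if }\beta=2,\\
\E(\phi_L-\phi_0)^2&\leq C&&\text{if }\beta>2.
\end{align*}
\end{cor}

In the whole range $\beta<2$ we also obtain the Berry-Esseen theorem, in the form proved for C$\beta$E in \cite{FTW}. Let $\Phi$ be the standard normal distribution function.

\begin{thm}\label{BE}
Assume \eqref{A} with $\beta<2$, and let $0<t\leq\infty$. Then, for $1\leq L\leq N/2$,
\[
\sup_{x\in\R}\left|\PP\left[\sqrt{\frac{\pi^2\beta}{2\ln(2+L)}}\,(\phi_L-\phi_0)\leq x\right]-\Phi(x)\right|\leq\frac{C}{\sqrt{\ln(2+L)}}.
\]
\end{thm}

The upper bounds in Theorem \ref{main} are lower bounds for a dual gas at inverse temperature $4/\beta$. Everything therefore rests on one estimate, which says that a lattice log-gas with $\beta<2$ screens completely, however small its activity. Given a symbol $G$ and a bounded function $\nu:\Z\to(0,\infty)$, consider the probability measure
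\begin{equation}\label{gas}
Q(q)\propto e^{-\langle q,Gq\rangle/2}\prod_{x\in\Z_N}\nu(q_x)\qquad\text{on }\Big\{q\in\Z^{\Z_N}:\sum_xq_x=0\Big\}.
\end{equation}

\begin{lem}\label{key}
Let $0<\beta\leq2$, and suppose that for all $k$ and all $m\in\Z$,
\begin{equation}\label{G}
|G(k)-\pi\beta/\lambda_k|\leq K,\qquad\nu(m+1)\nu(m-1)\geq\nu(m)^2/K.
\end{equation}
If $q$ has law $Q$, then, with $c,C,\gamma>0$ depending only on $\beta$ and $K$,
\[
G(k)\,\E|\hat q(k)|^2\geq\begin{cases}1-C\lambda_k^\gamma&\text{if }\beta<2,\\ c-C\lambda_k&\text{if }\beta=2.\end{cases}
\]
\end{lem}

Here is the idea. We subtract from $q$ an independent configuration $\sigma$ of zeros and ones, and reveal $q-\sigma$ together with a noisy observation of $\sigma$. What remains is exactly a $\beta=2$ ensemble with a random weight. To this ensemble we attach a function $T(\zeta)\in(0,1]$ on the unit disk, which compares its fluctuations near $\zeta/|\zeta|$, at scale $1-|\zeta|$, with those of the circular unitary ensemble. The function $-\ln T$ is subharmonic, so on average it cannot grow from small scales to large ones. This is enough for $\beta=2$. For $\beta<2$ the noise is log-correlated, and a second equation shows that it forces $T$ towards $1$ by a fixed factor at every scale.

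Several ingredients are known. The duality and the correlation inequality in \S\ref{prelim} are classical \cite{KH,Gi,FP}. The noisy observation is a Hubbard--Stratonovich transformation. That the critical model is related to free fermions was seen in \cite{GHM}. Chhaibi--Najnudel \cite{CN} connected log-correlated weights with C$\beta$E through Verblunsky coefficients, and Breuer--Duits \cite{BD} expressed the fluctuations of $\beta=2$ ensembles through the recurrence coefficients near the top degree. The second equation is the Toda equation for Toeplitz determinants \cite{AvM}, and $-\ln T$ resembles the entropy function of Bessonov--Denisov \cite{BeD}. The new step is to play the two equations against each other (Lemmas \ref{noise} and \ref{decay}).

Finally, we apply Theorem \ref{main} to linear statistics. Let $F=\sum_ja_jz^j$ be a real function in $H^{1/2}(S^1)$, and put
\[
F_N=\sum_{|j|<N/2}a_jz^j,\qquad X_N=\sum_{x\in\Z_N}F_N(z_x)(\phi_{x+1}-\phi_x),\qquad\varsigma^2=\frac4\beta\sum_{j\geq1}j|a_j|^2.
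\]

\begin{thm}\label{linear}
Fix $\beta,K$ and $0<t\leq\infty$, assume \eqref{A} for each $N$, and let $N\to\infty$. If $\beta<2$, then $X_N$ converges in law to a centered Gaussian variable of variance $\varsigma^2$, as for C$\beta$E. If $\beta=2$, then all limit points of $\E X_N^2$ lie in $[c\varsigma^2,(1-c)\varsigma^2]$. If $\beta>2$, then $\E X_N^2\to0$.
\end{thm}

We do not find the best exponent $\gamma$ or the limiting mobility at $\beta=2$. We also do not treat the continuous time model, or C$\beta$E itself in a periodic potential.

Below, $c,C,\gamma$ are positive constants that never depend on $N$; their values may vary, and we always take $\gamma\leq1$. Section \ref{prelim} collects the classical facts. Section \ref{trans} studies the function $T$, and \S\ref{proof} proves Lemma \ref{key} and Theorem \ref{main}. Corollary \ref{variance} and Theorem \ref{BE} are proved in \S\ref{count}, and Theorem \ref{linear} in \S\ref{app}.

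\section{Preliminary results}\label{prelim}

Let $I_m$ be the modified Bessel functions, so that $e^{t\cos\theta}=\sum_{m\in\Z}I_m(t)e^{im\theta}$. The \emph{dual gas} $q^*$ has the law \eqref{gas} with
\[
G^*=4\pi^2/A,\qquad\nu(m)=I_m(t)\ \ (t<\infty),\qquad\nu\equiv1\ \ (t=\infty).
\]
By \eqref{A} we have $|G^*(k)-\pi(4/\beta)/\lambda_k|\leq4\pi K^2/\beta$. The power series of $I_m$ gives $1\leq|m|!\,(2/t)^{|m|}I_m(t)\leq e^{t^2/4}$, and hence
\[
I_{m+1}(t)I_{m-1}(t)\geq e^{-t^2/2}\min(1/2,t^2/4)\,I_m(t)^2.
\]
So the dual gas satisfies \eqref{G} with $4/\beta$ in place of $\beta$, and with a constant depending only on $\beta,K,t$. For real $f$ with $\sum_xf_x=0$ we write
\[
V_f=\langle f,A^{-1}f\rangle,\qquad Y_f=2\pi\langle q^*,A^{-1}f\rangle.
\]

\begin{lem}\label{dual}
For every complex $s$,
\begin{equation}\label{duality}
\E e^{s\langle f,\phi\rangle}=e^{s^2V_f/2}\,\E\cos(sY_f).
\end{equation}
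Moreover $\mu(k)=1-G^*(k)\E|\hat q^*(k)|^2$, and
\begin{equation}\label{second}
\E\langle f,\phi\rangle^2=\sum_{k=1}^{N-1}\frac{|\hat f(k)|^2}{A(k)}\mu(k),\qquad\E Y_f^2=\sum_{k=1}^{N-1}\frac{|\hat f(k)|^2}{A(k)}(1-\mu(k)).
\end{equation}
\end{lem}

\begin{proof}
Let $\E_0$ refer to the sum of a centered Gaussian field with covariance $A^{-1}$ and an independent constant that is uniform on $\R/\Z$. For $t<\infty$, the law \eqref{SG} is this law tilted by $\exp(t\sum_x\cos2\pi\phi_x)$. Expand the tilt in its Fourier series. The terms with $\sum_xq_x\neq0$ vanish, and for the others
\[
\E_0\,e^{s\langle f,\phi\rangle+2\pi i\langle q,\phi\rangle}=\exp\Big(\frac{s^2}2V_f+2\pi is\langle q,A^{-1}f\rangle-\frac12\langle q,G^*q\rangle\Big).
\]
Since $q^*$ and $-q^*$ have the same law, \eqref{duality} follows. As $t\to\infty$, the function $e^{t\cos2\pi\theta}/I_0(t)$ is an approximate identity on $\R/\Z$, and $1\geq I_m(t)/I_0(t)\to1$. So the law \eqref{SG} converges to the law for $t=\infty$, together with its exponential moments, and \eqref{duality} passes to the limit.

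The coefficient of $s^2$ in \eqref{duality} gives $\E\langle f,\phi\rangle^2=V_f-\E Y_f^2$. Taking for $f$ the real and imaginary parts of $z_x^k$ gives the formula for $\mu(k)$. Then \eqref{second} follows from translation invariance.
\end{proof}

The next lemma is an instance of the inequalities of Ginibre \cite{Gi} and Fr\"ohlich--Park \cite{FP}.

\begin{lem}\label{mono}
For each $k$, the mobility $\mu(k)$ is nonincreasing in $t\in(0,\infty]$.
\end{lem}

\begin{proof}
Two independent samples $\phi,\phi'$ from $\E_0$ can be written as $\xi+\eta$ and $\xi-\eta$. Here $\xi,\eta$ are independent, and each is a Gaussian field with covariance $A^{-1}/2$ plus a uniform constant. The derivative in $t$ of $\E\langle f,\phi\rangle^2$ is the covariance of $\langle f,\phi\rangle^2$ and $\sum_x\cos2\pi\phi_x$. Computed with two copies, it is a positive multiple of
\[
-\sum_x\E\Big[\langle f,\xi\rangle\sin(2\pi\xi_x)\,\langle f,\eta\rangle\sin(2\pi\eta_x)\exp\Big(2t\sum_{x'}\cos(2\pi\xi_{x'})\cos(2\pi\eta_{x'})\Big)\Big].
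\]
After expanding the exponential, each expectation is a sum of squares with nonnegative coefficients. Thus $\E\langle f,\phi\rangle^2$ is nonincreasing, and the case $t=\infty$ follows by taking the limit.
\end{proof}

From now on we put
\[
n=\lfloor N/2\rfloor,\qquad\mathcal X=\Big\{\sigma\in\{0,1\}^{\Z_N}:\sum_x\sigma_x=n\Big\},
\]
so that $2\leq n\leq N-2$.

\begin{lem}\label{gauss}
There is a symbol $H$ with $|H(k)-2\pi/\lambda_k|\leq C_0$, for an absolute constant $C_0$, such that on $\mathcal X$
\[
\prod_{x<x'}|z_x-z_{x'}|^{2\sigma_x\sigma_{x'}}\propto e^{-\langle\sigma,H\sigma\rangle/2}.
\]
\end{lem}

\begin{proof}
Take the convolution kernel $-2\ln|z_x-1|$ for $x\neq0$, and $2\ln N$ for $x=0$. Its diagonal and its zero mode contribute only constants on $\mathcal X$. Gauss's formula for the digamma function $\Psi$ \cite[5.4.19]{DLMF} shows that its symbol is
\[
H(k)=2\ln N-2\sum_{x=1}^{N-1}\cos\frac{2\pi kx}{N}\,\ln|z_x-1|=2\Psi(1)-\Psi(k/N)-\Psi(1-k/N).
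\]
On $(0,1)$ we have $\Psi(s)=-1/s+O(1)$ and $1/s+1/(1-s)=\pi/\sin\pi s+O(1)$, which gives the bound.
\end{proof}

Lastly we recall some facts on orthogonal polynomials \cite[\S1.5 and \S4.1]{Si} and on determinantal processes \cite[Ch.~4]{HKPV}. Let $(y_x)_{x\in\Z_N}$ be distinct points of the unit circle, let $w_x>0$, and put
\begin{equation}\label{OPE}
Z_j=\sum_{X\subset\Z_N,\ |X|=j}\ \prod_{\{x,x'\}\subset X}|y_x-y_{x'}|^2\prod_{x\in X}w_x,\qquad0\leq j\leq N.
\end{equation}
The terms of this sum, divided by $Z_j$, define a determinantal process $X$. Its kernel is the orthogonal projection $\Pi_j$ of $\ell^2(w)$ onto the polynomials in $y$ of degree less than $j$. For complex $f$, with $\Var\xi=\E|\xi-\E\xi|^2$,
\begin{equation}\label{moments}
\E\sum_{x\in X}f_x=\tr(f\Pi_j),\qquad\Var\sum_{x\in X}f_x=\|(1-\Pi_j)f\Pi_j\|^2,
\end{equation}
where the norm is the Hilbert--Schmidt norm. Let $\varphi_0,\dots,\varphi_{N-1}$ be the orthonormal polynomials and $\alpha_0,\dots,\alpha_{N-2}$ the Verblunsky coefficients, so that $|\alpha_j|<1$. Then
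\begin{equation}\label{Tj}
T_j:=1-|\alpha_{j-1}|^2=\frac{Z_{j+1}Z_{j-1}}{Z_j^2},\qquad1\leq j\leq N-1,
\end{equation}
and, for $0\leq j\leq N-2$ and with $\alpha_{-1}=-1$,
\begin{equation}\label{hess}
y\varphi_j\in\sqrt{T_{j+1}}\,\varphi_{j+1}-\bar\alpha_j\alpha_{j-1}\varphi_j+\operatorname{span}(\varphi_0,\dots,\varphi_{j-1}).
\end{equation}
In particular, for $1\leq j\leq N-1$, the operator $(1-\Pi_j)y\Pi_j$ has a single nonzero matrix entry, and
\begin{equation}\label{varT}
\Var\sum_{x\in X}y_x=T_j.
\end{equation}

\section{The transmission coefficient and the variance of traces}\label{trans}

For $w\in(0,\infty)^{\Z_N}$, let $\mathbf P_w$ be the process \eqref{OPE} with $y_x=z_x$ and $j=n$, viewed as a law on $\mathcal X$. It does not change when $w$ is multiplied by a constant. For $|\zeta|<1$ let
\begin{equation}\label{B}
B_\zeta(z)=\frac{z-\zeta}{1-\bar\zeta z}=-\zeta+(1-|\zeta|^2)\sum_{k\geq1}\bar\zeta^{\,k-1}z^k.
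\end{equation}
We define the \emph{transmission coefficient} and the variances of the traces by
\[
T(\zeta,w)=\Var_w\sum_x\sigma_xB_\zeta(z_x),\qquad v_k(w)=\Var_w\sum_x\sigma_xz_x^k,
\]
and we write
\[
S=-\ln T,\qquad R=1-T,\qquad W=T^{-1/2}.
\]
We will differentiate $S$ in two ways: in $\zeta$, and along the family of weights
\begin{equation}\label{flow}
w_x\exp\big(\tau B_\zeta(z_x)+\bar\tau\overline{B_\zeta(z_x)}\big),\qquad\tau=\tau_1+i\tau_2.
\end{equation}
The gradient and Laplacian in $(\tau_1,\tau_2)$ at $\tau=0$, with $\zeta$ fixed, are denoted by $\nabla_\tau$ and $\Delta_\tau$.

\begin{lem}\label{two}
We have $0<T\leq1$, and there is a function $D=D(\zeta,w)\geq0$ such that
\begin{gather}
(1-|\zeta|^2)^2\,\partial_\zeta\partial_{\bar\zeta}S=D,\label{space}\\
\Delta_\tau S=4D-8R,\qquad|\nabla_\tau S|^2\leq8RD.\label{toda}
\end{gather}
For fixed $N$ and $\zeta$, the function $S$ is smooth in $\ln w$, with bounded first and second derivatives.
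\end{lem}

\begin{proof}
Fix $\zeta$ and let $y_x=B_\zeta(z_x)$. Since
\[
|y_x-y_{x'}|^2=|z_x-z_{x'}|^2|B_\zeta'(z_x)||B_\zeta'(z_{x'})|,
\]
the law $\mathbf P_w$ is also the $n$-point process \eqref{OPE} for the points $y_x$ and the weight $\tilde w_x=w_x|B_\zeta'(z_x)|^{1-n}$. Let $Z_j,\alpha_j,T_j,\Pi_j$ refer to $(y,\tilde w)$. By \eqref{varT}, $T=T_n\in(0,1]$ and $R=|\alpha_{n-1}|^2$. We set
\[
D=|\alpha_{n-2}|^2+|\alpha_n|^2=2-T_{n-1}-T_{n+1}.
\]

By \eqref{Tj},
\[
S=2\ln Z_n-\ln Z_{n+1}-\ln Z_{n-1}.
\]
Each $Z_j$ is a finite sum of exponentials of linear forms in $\ln w$, with positive coefficients, and this proves the last assertion. Along \eqref{flow}, the formulas \eqref{moments}, \eqref{hess} and \eqref{varT} give
\[
\partial_\tau\ln Z_j=-\sum_{l<j}\bar\alpha_l\alpha_{l-1},\qquad\partial_\tau\partial_{\bar\tau}\ln Z_j=T_j.
\]
Consequently
\[
\partial_\tau S=\bar\alpha_n\alpha_{n-1}-\bar\alpha_{n-1}\alpha_{n-2},\qquad\partial_\tau\partial_{\bar\tau}S=2T_n-T_{n+1}-T_{n-1}=D-2R.
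\]
Since $\Delta_\tau=4\partial_\tau\partial_{\bar\tau}$ and $|\nabla_\tau S|=2|\partial_\tau S|$, we obtain \eqref{toda}.

To prove \eqref{space}, let $\zeta'$ vary and put $\omega=B_\zeta(\zeta')$. The maps $B_{\zeta'}$ and $B_\omega\circ B_\zeta$ differ by a rotation. Hence, by \eqref{moments} and \eqref{B},
\[
T(\zeta',w)=(1-|\omega|^2)^2\Big\|\sum_{k\geq1}\bar\omega^{k-1}M_k\Big\|^2,\qquad M_k=(1-\Pi_n)y^k\Pi_n.
\]
The left side of \eqref{space} equals $\partial_\omega\partial_{\bar\omega}S$ at $\omega=0$, which is
\[
2-\frac{\|M_1\|^2\|M_2\|^2-|\tr(M_1^*M_2)|^2}{\|M_1\|^4}.
\]
Use the basis $(\varphi_j)$ and \eqref{hess}. The only nonzero entry of $M_1$ is $\sqrt{T_n}$, in position $(n,n-1)$. Outside that position, the only nonzero entries of $M_2$ are $\sqrt{T_nT_{n+1}}$ at $(n+1,n-1)$ and $\sqrt{T_{n-1}T_n}$ at $(n,n-2)$. So the fraction equals $T_{n+1}+T_{n-1}$, and \eqref{space} follows.
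\end{proof}

For a function $h$ on the disk, $[h]_r$ will denote its mean over the circle $|\zeta|=r$.

\begin{lem}\label{traces}
For every $w$, the sequence $(k-v_k)_{k\geq0}$ is nonnegative and nondecreasing, and $v_l\leq(l/k)^2v_k+k$ for all $k,l\geq1$. Moreover
\begin{equation}\label{abel}
[T]_r=(1-r^2)^2\sum_{l\geq1}r^{2l-2}v_l,\qquad[R]_r=(1-r^2)^2\sum_{l\geq1}r^{2l-2}(l-v_l).
\end{equation}
\end{lem}

\begin{proof}
Let $P_k$ be the orthogonal projection of $\ell^2(w)$ onto the span of $z^k,\dots,z^{k+n-1}$. Multiplication by $z$ is unitary and conjugates $P_k$ to $P_{k+1}$. By \eqref{moments},
\[
v_k=n-\tr(P_0P_k)=\tfrac12\|P_0-P_k\|^2.
\]
The ranges of $P_k$ and $P_{k+1}$ share a subspace of dimension $n-1$, so $P_{k+1}-P_k$ is a difference of two projections of rank one. This gives $|v_{k+1}-v_k|\leq1$, and the first claim follows because $v_0=0$. The triangle inequality gives $v_{mk}\leq m^2v_k$, and taking $m=\lfloor l/k\rfloor$ yields $v_l\leq m^2v_k+k$. Finally, \eqref{abel} follows from \eqref{B}, Parseval's identity and $(1-r^2)^2\sum_llr^{2l-2}=1$.
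\end{proof}

The next lemma says that, under log-correlated noise, $D$ cannot be much smaller than $R$ on average.

\begin{lem}\label{noise}
Let $g$ be a centered real Gaussian field on $\Z_N$ whose covariance is a symbol $\Gamma$ with $\Gamma(k)\geq\kappa/\lambda_k$, where $\kappa>0$. Let $w=w^0e^g$ with $w^0$ deterministic. If $1-|\zeta|^2\geq1/N$, then
\[
\E[WD]\geq c\,\E[W-1],
\]
where $c>0$ depends only on $\kappa$.
\end{lem}

\begin{proof}
Let $y_x=B_\zeta(z_x)$, $u_1=2\operatorname{Re}y$ and $u_2=-2\operatorname{Im}y$. The derivative $\partial_i$ in $\tau_i$ is the derivative with respect to $g$ in the direction $u_i$. We may subtract from $u_i$ its mean, since $S$ does not see constants. With $\xi_i=\langle\Gamma^{-1}u_i,g\rangle$, Gaussian integration by parts reads
\[
\E[\partial_iF]=\E[F\xi_i].
\]
All functions $F$ below, and their derivatives, grow at most exponentially in $g$ by Lemma \ref{two}.

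We first bound $v:=\partial_1\xi_1+\partial_2\xi_2=4\sum_{k=1}^{N-1}|\hat y(k)|^2/\Gamma(k)$. By \eqref{B},
\[
\hat y(k)=\sqrt N\,(1-|\zeta|^2)\frac{\bar\zeta^{\,k-1}}{1-\bar\zeta^N},\qquad1\leq k\leq N-1.
\]
Using $|\zeta|^N\leq e^{-1/2}$ and $\lambda_k\leq2\pi k/N$, we get
\begin{equation}\label{CM}
v\leq\frac{8\pi}{\kappa(1-e^{-1/2})^2}\,(1-|\zeta|^2)^2\sum_{k\geq1}k|\zeta|^{2k-2}=\frac{8\pi}{\kappa(1-e^{-1/2})^2}.
\end{equation}

Write $\xi=(\xi_1,\xi_2)$ and
\[
a=\E[WR],\qquad b=\E[WD],\qquad X=\E[WR|\xi|^2].
\]
By \eqref{toda} and the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
\E\big[W|\xi||\nabla_\tau S|\big]\leq\sqrt{8bX}.
\end{equation}
Since $WR=2\sinh(S/2)$, we have $|\nabla_\tau(WR)|\leq W|\nabla_\tau S|$. Integrating by parts with $F=WR\xi_i$ and summing over $i$, we find
\[
X=va+\E[\xi\cdot\nabla_\tau(WR)]\leq va+\sqrt{8bX}.
\]
Therefore $X\leq2va+8b$. Next we integrate by parts with $F=W\partial_iS$. By \eqref{toda}, \eqref{CS} and $R\leq1$,
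\[
8a-4b=-\E[W\Delta_\tau S]=\tfrac12\E[W|\nabla_\tau S|^2]-\E[W\,\xi\cdot\nabla_\tau S]\leq4b+\sqrt{8bX}.
\]
Inserting the bound on $X$ gives
\[
8a\leq16b+4\sqrt{vab}\leq16b+4a+vb,
\]
that is, $b\geq4a/(16+v)$. The lemma follows from \eqref{CM} and $WR=W-W^{-1}\geq W-1$.
\end{proof}

Define the radii $r_j$ by $1-r_j^2=2^{-j}$ for $j\geq0$, and let $\ell=\lfloor\log_2N\rfloor$. The circle $|\zeta|=r_\ell$ corresponds to the scale of the lattice. A bound on that circle controls all larger scales.

\begin{lem}\label{decay}
Let $w$ be a random weight such that $\E W(\zeta,w)\leq M$ whenever $|\zeta|=r_\ell$.
\begin{enumerate}
\item[(a)] There is $c>0$, depending only on $M$, such that $\E v_k\geq ck$ for $1\leq k\leq cN$.
\item[(b)] Suppose in addition that $w=w^0e^g$, where $g$ is as in Lemma \ref{noise} and is independent of $w^0$. Then, with $C,\gamma$ depending only on $M$ and $\kappa$,
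\[
\E v_k\geq k\big(1-C(k/N)^\gamma\big),\qquad1\leq k\leq N/2.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Since $W=e^{S/2}$, equation \eqref{space} gives
\[
\partial_\zeta\partial_{\bar\zeta}W\geq\frac{WD}{2(1-|\zeta|^2)^2}\geq0.
\]
Put $u(r)=\E[W]_r-1\geq0$. We apply Green's formula for each $w$ and then Tonelli's theorem. This shows that $u$ is nondecreasing, that $u\leq M-1$ on $[0,r_\ell]$, and that for $r<r'\leq r_\ell$,
\begin{equation}\label{green}
u(r')-u(r)\geq2\int_r^{r'}\frac{d\varrho}{\varrho}\int_0^\varrho\frac{\E[WD]_s}{(1-s^2)^2}\,s\,ds.
\end{equation}

(a) By Jensen's inequality, $\E[T]_r\geq c_0:=M^{-2}$ for $r\leq r_\ell$. On the other hand, Lemma \ref{traces} gives
\[
\E[T]_r\leq\frac{2\,\E v_k}{k^2(1-r^2)}+k(1-r^2).
\]
If $k\leq c_0N/4$, we may choose $1-r^2=c_0/(2k)\geq2^{-\ell}$, and we obtain $\E v_k\geq c_0^2k/8$.

(b) Lemma \ref{noise}, applied conditionally on $w^0$, gives $\E[WD]_s\geq c\,u(s)$ for $s\leq r_\ell$. Let $j+2\leq\ell$. We have
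\[
r_{j+2}-r_{j+1}\geq2^{-j-3},\qquad\int_{r_j}^{r_{j+1}}\frac{s\,ds}{(1-s^2)^2}=2^{j-1}.
\]
So \eqref{green} and the monotonicity of $u$ yield
\[
u(r_{j+2})\geq u(r_{j+1})+\frac c8u(r_j)\geq\Big(1+\frac c8\Big)u(r_j).
\]
By iteration, $u(r_j)\leq C(2^j/N)^\gamma$ for $0\leq j\leq\ell$.

Given $k\leq N/2$, choose $j$ with $2^{j-1}<k\leq2^j$; then $j\leq\ell$. By \eqref{abel} and the monotonicity of $l-v_l$,
\[
[R]_{r_j}\geq(k-v_k)(1-r_j^2)\,r_j^{2k-2}\geq\frac{k-v_k}{2ek}.
\]
Since $R\leq S\leq2(W-1)$, we conclude that $k-\E v_k\leq4ek\,u(r_j)\leq Ck(k/N)^\gamma$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

We first represent the gas \eqref{gas} by means of the processes $\mathbf P_w$. Assume the hypotheses of Lemma \ref{key}. With $H$ and $C_0$ as in Lemma \ref{gauss}, define the symbol
\[
\Gamma(k)=H(k)-G(k)+K+C_0+1.
\]
It satisfies
\begin{equation}\label{Gamma}
\frac{\pi(2-\beta)}{\lambda_k}+1\leq\Gamma(k)\leq\frac{2\pi}{\lambda_k}+C.
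\end{equation}
This is where the assumption $\beta\leq2$ enters. Take three independent objects: $q$ with law $Q$, a uniform element $\sigma$ of $\mathcal X$, and a centered Gaussian field $g$ with covariance $\Gamma$. Put
\begin{equation}\label{w}
\chi=q-\sigma,\qquad\psi=\Gamma\sigma+g,\qquad w_x=\frac{\nu(\chi_x+1)}{\nu(\chi_x)}\exp\big(\psi_x-(G\chi)_x\big).
\end{equation}
The weight $w$ is a function of $(\chi,\psi)$. It also has the form $w^0e^g$, where $w^0$ is a function of $(q,\sigma)$ and hence independent of $g$.

\begin{lem}\label{mix}
Conditionally on $(\chi,\psi)$, the configuration $\sigma$ has law $\mathbf P_w$.
\end{lem}

\begin{proof}
We always have $\sum_x\chi_x=-n$, so $\chi+\sigma$ is neutral for every $\sigma\in\mathcal X$. The joint density of $(\chi,\psi,\sigma)$ is proportional to
\begin{equation}\label{joint}
Q(\chi+\sigma)\exp\Big(-\frac12\big\langle\psi-\Gamma\sigma,\Gamma^{-1}(\psi-\Gamma\sigma)\big\rangle\Big).
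\end{equation}
As a function of $\sigma\in\mathcal X$, this is proportional to
\[
\exp\Big(-\frac12\langle\sigma,(G+\Gamma)\sigma\rangle\Big)\prod_xw_x^{\sigma_x}.
\]
The symbols $G+\Gamma$ and $H$ differ by a constant, and $\sum_{k\neq0}|\hat\sigma(k)|^2=n-n^2/N$ on $\mathcal X$. So the claim follows from Lemma \ref{gauss}.
\end{proof}

We now check the hypothesis of Lemma \ref{decay}. Only local moves of the charges are needed.

\begin{lem}\label{micro}For the weight \eqref{w} and $|\zeta|=r_\ell$, we have $\E W(\zeta,w)\leq C$.
\end{lem}

\begin{proof}
For $x\in\Z_N$, let $\sigma^x$ be $\sigma$ with the values at $x$ and $x+1$ exchanged, and put
\[
U_x=\mathbf 1_{\{\sigma_x\neq\sigma_{x+1}\}}\min\Big(1,\frac{\mathbf P_w(\sigma^x)}{\mathbf P_w(\sigma)}\Big).
\]
Let $y_x=B_\zeta(z_x)$. A variance is at least the mean of a conditional variance. We condition on the pair $\{\sigma,\sigma^x\}$ and use $pp'/(p+p')\geq\frac12\min(p,p')$. Together with Lemma \ref{mix}, this gives
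\[
T(\zeta,w)\geq\tfrac14|y_x-y_{x+1}|^2\,\E[U_x\mid\chi,\psi].
\]
Let $z_{x_0}$ be a site nearest to $\zeta$, and let $x=x_0+j-1$ with $1\leq j\leq N-1$. Since $1/N\leq1-|\zeta|^2\leq2/N$,
\[
|y_x-y_{x+1}|=\frac{(1-|\zeta|^2)|z_x-z_{x+1}|}{|z_x-\zeta||z_{x+1}-\zeta|}\geq\frac c{j^2}.
\]
Hence
\begin{equation}\label{U1}
\E[U_x/T]\leq Cj^4.
\end{equation}

Next fix $\sigma$ with $\sigma_x\neq\sigma_{x+1}$, and let $d=\sigma^x-\sigma=\pm(\delta_x-\delta_{x+1})$. By \eqref{joint},
\[
\frac{\mathbf P_w(\sigma)}{\mathbf P_w(\sigma^x)}=\frac{Q(q)}{Q(q+d)}\exp\Big(-\langle d,g\rangle+\frac12\langle d,\Gamma d\rangle\Big).
\]
Because $|\hat d(k)|^2=\lambda_k^2/N$, both $\langle d,Gd\rangle$ and $\langle d,\Gamma d\rangle$ are bounded by $C$. Thus the exponential has expectation at most $C$. Also, by \eqref{G},
\[
Q(q+d)Q(q-d)\geq K^{-2}e^{-\langle d,Gd\rangle}Q(q)^2,
\]
so that
\[
\E\frac{Q(q)}{Q(q+d)}\leq C\,\E\frac{Q(q-d)}{Q(q)}=C.
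\]
As $q,\sigma,g$ are independent, it follows that
\begin{equation}\label{U2}
\E[U_x^{-1}\mid\sigma]\leq C\qquad\text{on }\{\sigma_x\neq\sigma_{x+1}\}.
\end{equation}

The events $E_j=\{\sigma_{x_0}=\dots=\sigma_{x_0+j-1}\neq\sigma_{x_0+j}\}$, $1\leq j\leq N-1$, form a partition. Since $\sigma$ is uniform and $\max(n,N-n)\leq3N/5$, we have $\PP(E_j)\leq2(3/5)^j$. By the Cauchy--Schwarz inequality, \eqref{U1} and \eqref{U2}, with $x=x_0+j-1$ in the $j$-th term,
\[
\E W=\sum_j\E\big[T^{-1/2}\mathbf 1_{E_j}\big]\leq\sum_j\E[U_x/T]^{1/2}\,\E\big[U_x^{-1}\mathbf 1_{E_j}\big]^{1/2}\leq C\sum_jj^2(3/5)^{j/2}\leq C.\qedhere
\]
\end{proof}

\subsection{Proof of Lemma \ref{key}}
\begin{proof}
By symmetry we may take $k\leq N/2$. Then $4k/N\leq\lambda_k\leq2\pi k/N$. We may also assume that $\lambda_k$ is smaller than a suitable constant, for otherwise the bounds are trivial when $C$ is large. Write $s=\E|\hat q(k)|^2$.

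By Lemma \ref{mix}, the conditional variance of $\hat q(k)=\hat\chi(k)+\hat\sigma(k)$ given $(\chi,\psi)$ is $v_k(w)/N$. The variable
\[
\hat\chi(k)+\hat\psi(k)/\Gamma(k)=\hat q(k)+\hat g(k)/\Gamma(k)
\]
is a function of $(\chi,\psi)$. The conditional mean is the best predictor, so for every real $\theta$,
\[
\frac{\E v_k}N\leq\E\Big|\hat q(k)-\theta\Big(\hat q(k)+\frac{\hat g(k)}{\Gamma(k)}\Big)\Big|^2=(1-\theta)^2s+\frac{\theta^2}{\Gamma(k)}.
\]
The minimum over $\theta$ is $s/(1+s\Gamma(k))$. Therefore
\begin{equation}\label{predict}
\frac1s\leq\frac N{\E v_k}-\Gamma(k).
\end{equation}

If $\beta=2$, then Lemmas \ref{micro} and \ref{decay}(a) give $s\geq\E v_k/N\geq c\lambda_k$. By \eqref{G}, $G(k)s\geq c-C\lambda_k$.

If $\beta<2$, then by \eqref{Gamma} we may use Lemma \ref{decay}(b) with $\kappa=\pi(2-\beta)$. Hence \eqref{predict} gives
\[
\frac1s\leq\frac{2\pi}{\lambda_k}(1+C\lambda_k^\gamma)-\frac{\pi(2-\beta)}{\lambda_k}\leq G(k)(1+C\lambda_k^\gamma),
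\]
and so $G(k)s\geq1-C\lambda_k^\gamma$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
\begin{proof}
Lemma \ref{dual} shows that $0\leq\mu(k)\leq1$.

Let $\beta\leq2$. For $t=\infty$, the increments $q_x=\phi_{x+1}-\phi_x$ have the law \eqref{gas} with $\nu\equiv1$ and $G(k)=A(k)/\lambda_k^2$. Condition \eqref{G} follows from \eqref{A}, and $\mu(k)=G(k)\E|\hat q(k)|^2$. So Lemma \ref{key} gives the lower bounds for $t=\infty$, and Lemma \ref{mono} extends them to all $t$.

Let $\beta\geq2$. The dual gas satisfies \eqref{G} with inverse temperature $4/\beta\leq2$, and $1-\mu(k)=G^*(k)\E|\hat q^*(k)|^2$ by Lemma \ref{dual}. Applying Lemma \ref{key} to $q^*$ gives the upper bounds.
\end{proof}

\section{Results for the counting function}\label{count}

In this section $f=\delta_L-\delta_0$ with $1\leq L\leq N/2$. Thus $\langle f,\phi\rangle=\phi_L-\phi_0$ and $|\hat f(k)|^2=|z_{kL}-1|^2/N\leq4/N$.

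\subsection{Proof of Corollary \ref{variance}}
\begin{proof}
The identity $\sin^2(L\theta)/\sin\theta=\sum_{j=1}^L\sin(2j-1)\theta$ gives
\[
\sum_{k=1}^{N-1}\frac{|\hat f(k)|^2}{\lambda_k}=\frac2N\sum_{j=1}^L\cot\frac{(2j-1)\pi}{2N}=\frac2\pi\ln L+O(1).
\]
By \eqref{A}, $1/A(k)=1/(\pi\beta\lambda_k)+O(1)$, and hence
\begin{equation}\label{Vf}
V_f=\frac{2\ln L}{\pi^2\beta}+O(1).
\end{equation}
Moreover,
\[
\sum_{k=1}^{N-1}\frac{|\hat f(k)|^2}{A(k)}\lambda_k^\gamma\leq\frac{4K}N\sum_{k=1}^{N-1}\lambda_k^{\gamma-1}\leq C.
\]
The three statements now follow by inserting Theorem \ref{main} into \eqref{second}.
\end{proof}

\subsection{Proof of Theorem \ref{BE}}
We first prove the analogue of the characteristic function estimate in \cite[Lemma 1.1]{FTW}. From there the argument is the same as for C$\beta$E.

\begin{lem}\label{char}
If $\beta<2$, there is $s_0>0$, independent of $N$ and $L$, such that for real $s$ with $|s|\leq s_0$,
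\[
\big|\E e^{is(\phi_L-\phi_0)}-e^{-s^2V_f/2}\big|\leq Cs^2e^{-s^2V_f/2}.
\]
\end{lem}

\begin{proof}
For every real $h$ with zero sum, \eqref{duality} gives
\begin{equation}\label{cosh}
\E e^{is\langle h,\phi\rangle}=e^{-s^2V_h/2}\,\E\cosh(sY_h).
\end{equation}
In particular $\E\cosh(sY_h)\leq e^{s^2V_h/2}$.

For $m\geq1$ write $f=f'+f''$, where $f'$ contains the Fourier modes with $\lambda_k\geq e^{-m}$. Then
\[
V_{f'}\leq\frac{4K}N\sum_{\lambda_k\geq e^{-m}}\frac1{\lambda_k}\leq Cm,
\]
and Chernoff's bound gives $\PP(|Y_{f'}|>m)\leq Ce^{-cm}$. By \eqref{second} and Theorem \ref{main},
\[
\E Y_{f''}^2\leq\frac CN\sum_{0<\lambda_k<e^{-m}}\lambda_k^{\gamma-1}\leq Ce^{-\gamma m}.
\]
Therefore $\PP(|Y_f|>2m)\leq Ce^{-cm}$ for all $m\geq1$. For $s_0$ small and $|s|\leq s_0$, it follows that
\[
0\leq\E\cosh(sY_f)-1\leq s^2\,\E\big[Y_f^2e^{s_0|Y_f|}\big]\leq Cs^2.
\]
We conclude by \eqref{cosh} with $h=f$.
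\end{proof}

\begin{proof}[Proof of Theorem \ref{BE}]
The statement is trivial for bounded $L$, so we may assume $V_f\geq1$. We apply Esseen's smoothing inequality \cite[XVI.3]{Fe} to $(\phi_L-\phi_0)/\sqrt{V_f}$, with cutoff $s_0\sqrt{V_f}$. By Lemma \ref{char},
\[
\sup_x\Big|\PP\big[\phi_L-\phi_0\leq x\sqrt{V_f}\big]-\Phi(x)\Big|\leq\frac C{V_f}\int_\R|s|e^{-s^2/2}\,ds+\frac C{\sqrt{V_f}}\leq\frac C{\sqrt{V_f}}.
\]
By \eqref{Vf}, replacing $V_f$ with $2\ln(2+L)/(\pi^2\beta)$ adds an error of at most $C/\ln(2+L)$.
\end{proof}

\section{Application: normality of linear statistics}\label{app}

\begin{proof}[Proof of Theorem \ref{linear}]
Summation by parts gives $X_N=\langle f,\phi\rangle$ with $f_x=F_N(z_{x-1})-F_N(z_x)$. Reading frequencies modulo $N$, we have $|\hat f(j)|^2=N\lambda_j^2|a_j|^2$ for $0<|j|<N/2$, and the other Fourier coefficients of $f$ vanish. By \eqref{A},
\[
\frac{N\lambda_j^2}{A(j)}\leq2\pi K|j|,\qquad\lim_{N\to\infty}\frac{N\lambda_j^2}{A(j)}=\frac{2|j|}\beta\quad\text{for fixed }j\neq0.
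\]
Since $F\in H^{1/2}(S^1)$, dominated convergence applies to $V_f$ and to both sums in \eqref{second}. In particular $V_f\to\varsigma^2$. For fixed $j$ we have $\lambda_j\to0$, so the statements for $\beta\geq2$ follow from Theorem \ref{main}.

For $\beta<2$ the same argument gives $\E Y_f^2\to0$. Then \eqref{duality} shows that $\E e^{sX_N}\to e^{s^2\varsigma^2/2}$ for every real $s$, which implies the convergence in law.
\end{proof}

\end{document}
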